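\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]

\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\T}{\mathbb T}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\U}{\mathrm U}
\newcommand{\St}{\mathrm{St}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\sss}{\mathrm{ss}}
\newcommand{\Fss}{\text{\rm F-ss}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Compatibility for $l$-adic forms on $\U(3)$]{Local-global compatibility for $l$-adic automorphic forms on $\U(3)$}
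\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the supersingular curves on Picard modular surfaces and a derived form of Mazur's principle, we prove local-global compatibility away from $l$, monodromy included, for the $l$-adic eigenforms on a definite unitary group in three variables whose Galois representation is irreducible. The form need not be classical or of finite slope. The prime $l$ and the residual representation are arbitrary, and the place may be split, inert or ramified. We exclude one local configuration at split places, which never arises for classical forms. Ihara's lemma and level lowering for these forms follow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

Let $F$ be a totally real field, $E$ a totally imaginary quadratic extension with conjugation $c$, and $G$ the unitary group of the standard hermitian form on $E^3$. Fix a prime $l$ and an isomorphism $\Ql\simeq\mathbb C$. For a finite place $v\nmid l$ of $F$ and a place $w\mid v$ of $E$, put $G_v=G(F_v)$. Let $W_w$ be the Weil group of $E_w$ and $\nu$ its norm character.

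An irreducible representation $\tau$ of $G_v$ belongs to an $L$-packet \cite{Ro}. The base change of this packet corresponds to a Frobenius-semisimple Weil--Deligne representation $r(\tau)$ of $W_w$, of dimension $3$. We call the representations obtained in this way \emph{parameters}.

Blasius and Rogawski \cite{BR} attach a Galois representation $\rho_\pi$ to each automorphic representation $\pi$ of $G$. We twist it so that $\rho_\pi^c\simeq\rho_\pi^\vee$. For these classical forms the following is known.

\begin{thm}\label{classical}
If the base change of $\pi$ is cuspidal, then $\WD(\rho_\pi|_{W_w})^{\Fss}\simeq r(\pi_v)$ for all $w\nmid l$.
\end{thm}

Bella\"iche \cite{Be} deduced this from the work of Harris and Taylor \cite{HT}, up to semisimplification and for a set of $l$ of density one. The full statement, and its analogue in every dimension, is due to Taylor--Yoshida, Shin and Caraiani \cite{TY,Sh,Ca}. Our purpose is to extend it to $l$-adic automorphic forms.

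Let $L/\Q_l$ be a sufficiently large finite extension, with ring of integers $\OO$. Let $S$ be a finite set of finite places of $F$, containing those above $l$ and those ramified in $E$, and let $K^S$ be a product of hyperspecial subgroups outside $S$. Put
\[
\Pi=\varinjlim_{K'}\ \mathcal C^0\bigl(G(F)\backslash G(\A_{F,f})/K'K^S,\ L\bigr),
\]
where $K'$ runs over the compact open subgroups of $\prod_{v\in S,\,v\nmid l}G_v$. Let $\HH$ be the tensor product of the spherical Hecke $\OO$-algebras at the split places outside $S$. An \emph{eigensystem} is a homomorphism $x:\HH\to\OO$ such that
\[
\Pi_x:=\Pi[x]\otimes_L\Ql\neq0 .
\]
It has a semisimple Galois representation $\rho_x$ of dimension $3$, with $\rho_x^c\simeq\rho_x^\vee$. A classical $\pi$ of any weight, unramified outside $S$, defines an eigensystem with $\rho_x=\rho_\pi$ and $\pi_v\subset\Pi_x$.

Call a parameter \emph{generic} if its monodromy operator $N$ has maximal rank among the parameters with the same semisimplification. The parameters in Theorem~\ref{classical} are pure, hence generic. For $l$-adic forms there is no purity, and $N$ can drop at special points of a family.

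If $r$ is not generic, its $L$-packet has one element, the Langlands quotient of a reducible standard module $I(r)$. In one case, called (U2) in \S\ref{local}, this quotient is Rogawski's $\pi^n$. It then forms an Arthur packet together with a supercuspidal representation $\pi^s$.

Finally, call $r$ \emph{exceptional} if $v$ splits in $E$, $N=0$, and $r\simeq\chi\oplus\chi\oplus\chi\nu^{\pm1}$ for some character $\chi$. Such a parameter is not generic.

\begin{thm}\label{main}
Let $x$ be an eigensystem such that $\rho_x$ is irreducible. Let $v\in S$ be prime to $l$, let $w\mid v$, and suppose that $r=\WD(\rho_x|_{W_w})^{\Fss}$ is not exceptional.
\begin{enumerate}
\item If $r$ is generic, every irreducible $G_v$-subquotient $\tau$ of $\Pi_x$ satisfies $r(\tau)\simeq r$.
\item If $r$ is not generic and not of type {\rm(U2)}, then $\Pi_x$ is a direct sum of copies of $I(r)$ as a representation of $G_v$.
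\item If $r$ is not generic and is of type {\rm(U2)}, then $\Pi_x$ is a direct sum of copies of $I(r)$ and of $\pi^s$, and both occur.
\end{enumerate}
\end{thm}

In particular the $G_v$-module $\Pi_x$ determines $r$, monodromy included. The condition $v\in S$ is harmless, since $S$ can be enlarged.

\begin{cor}
Keep the hypotheses of Theorem~\ref{main}.
\begin{enumerate}
\item Every irreducible $G_v$-subrepresentation of $\Pi_x$ has a generic parameter.
\item If $v$ is unramified in $E$ and $\rho_x$ is unramified at $w$, then $\Pi_x$ has a non-zero vector fixed by a hyperspecial subgroup of $G_v$.
\end{enumerate}
\end{cor}

\begin{proof}
The socle of $I(r)$ and the representation $\pi^s$ have generic parameters (\S\ref{local}), which gives (1). Let $r$ be unramified. If it is generic, its packet consists of one irreducible unramified principal series. If not, $I(r)$ is an unramified principal series. This gives (2).
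\end{proof}

The model for Theorem~\ref{main} is Emerton's theorem for $\GL_2/\Q$ \cite{Em}, together with the correspondence in families of Emerton and Helm \cite{EH}. In rank two, see also Paulin \cite{Pa}, Newton \cite{Ne} and Chojecki--Sorensen \cite{CS}.

In higher rank, interpolation of Theorem~\ref{classical} gives the semisimplification and an upper bound for $N$ \cite{BC,JNS}. Sorensen \cite{So} obtains the correspondence in families at split places assuming Ihara's lemma. Yang \cite{Ya} proves that lemma modulo $l$ for generic maximal ideals, when $l$ is banal, Frobenius is regular semisimple, and $F_v\ne\Q_p$ is unramified over $\Q_p$. Level lowering modulo $l$ is known under Taylor--Wiles hypotheses \cite{Ge}. Zhao \cite{Zh} proves level raising towards the Steinberg representation at inert places on the eigenvariety of $\U(3)/\Q$.

Two things are not proved here. We say nothing about exceptional parameters, for which our local argument fails because of the repeated character. We also do not show that Frobenius acts semisimply on $\rho_\pi$.

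\subsection{Method}

Let $G'$ be a unitary group in three variables for $E/F$, of signature $(2,1)$ at one real place and definite at the others. As $3$ is odd, we can identify $G'(\A_{F,f})$ with $G(\A_{F,f})$. Let $X_K$ be the Shimura surfaces of $G'$. They are defined over $E$, and are projective unless $F=\Q$. Put
\[
H=\varinjlim_{K'}\Bigl(\varprojlim_m\varinjlim_{K_l}H^2\bigl(X_{K_lK'K^S,\bar E},\OO/l^m\bigr)(1)\Bigr)\otimes_\OO\Ql,
\qquad H_x=H[x].
\]
The first step moves the problem from $\Pi_x$ to $H_x$, on which the Galois group acts.

\begin{prop}\label{global}
Suppose that $\rho_x$ is irreducible. After discarding finitely many places from $\HH$, which does not change $\Pi_x$, the following hold.
\begin{itemize}
\item[(a)] Some $\Delta\in\HH$ with $x(\Delta)\neq0$ kills $H^i(X_{K,\bar E},\OO/l^m)$ for $i\le1$, for all $m$ and all $K=K_SK^S$.
\item[(b)] We have $H_x\simeq\rho_x\otimes M$ for a smooth representation $M$ of $G_v$.
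\item[(c)] As representations of $G_v$, $\Pi_x$ is a direct summand of $H_x$, and $H_x$ is a direct summand of $\Pi_x^{\oplus9}$.
\end{itemize}
\end{prop}

As in \cite{Be}, the proof uses an auxiliary inert place. Here it supplies the supersingular curves, whose intersection matrix was computed by Xiao and Zhu \cite{XZ}.

The second step concerns a short list of inclusions $\sigma\subset\tilde\sigma$ of representations of $G_v$, the \emph{elementary pairs} of \S\ref{local}. Each comes with a character $\chi$ that occurs once in its semisimple parameter. Passing from $\sigma$ to $\tilde\sigma/\sigma$ removes the monodromy from $\chi$ to $\chi\nu$.

\begin{prop}\label{mazur}
Let $\sigma\subset\tilde\sigma$ be an elementary pair with semisimple parameter $r^{\sss}$. If $N$ kills the $\chi$-line of $r$, the restriction map
\[
\Hom_{G_v}(\tilde\sigma,M)\longrightarrow\Hom_{G_v}(\sigma,M)
\]
is bijective. Otherwise $\Hom_{G_v}(\tilde\sigma,M)=0$. In case {\rm(U2)} we also have $\Hom_{G_v}(\sigma,M)\simeq\Hom_{G_v}(\pi^s,M)$.
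\end{prop}

This is a form of Mazur's principle; see \cite{He,Bo2} for earlier versions on unitary Shimura varieties. We deduce it from an exact triangle of sheaves on the stack of $G$-bundles of Fargues and Scholze \cite{FS}, using the Igusa stacks of \cite{DHKZ}. No integral model at $v$ is needed, and this is what allows arbitrary ramification. Igusa stacks were applied to Ihara's lemma in \cite{Ya}. Invertible summands of Hecke operators were used for unitary groups in \cite{BHN}.

\section{Notation and recollections}

\subsection{Notation}

Frobenius elements are geometric and correspond to uniformizers. Thus $N$ maps the $\psi$-part of a Weil--Deligne representation to its $\psi\nu$-part. Let $\Gamma$ be the Galois group of the maximal extension of $E$ unramified outside $S$. Levels are neat, and cohomology is taken over $\bar E$.

Let $\gamma$ be a complex conjugation. Since $\rho_x^c\simeq\rho_x^\vee$, there is a matrix $B$ with
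\begin{equation}\label{pol}
\rho_x(\gamma g\gamma^{-1})=B\,{}^t\!\rho_x(g)^{-1}B^{-1}.
\end{equation}
When $\rho_x$ is irreducible, Schur's lemma gives ${}^tB=\pm B$, and the sign is $+$ because the dimension is odd. So at a non-split place $r$ is conjugate-orthogonal, and is a parameter \cite[Theorem 8.1]{GGP}.

\subsection{Local representations}\label{local}

We list the semisimple parameters that admit a non-zero $N$. Every other semisimple parameter underlies exactly one parameter.

\subsubsection{Split places}

Identify $G_v$ with $\GL_3(E_w)$. We write $\times$ for normalized induction from \emph{lower} triangular parabolic subgroups. Thus $\chi\times\chi\nu$ has a twisted Steinberg subrepresentation $\St(\chi,\chi\nu)$ and a one-dimensional quotient $1(\chi,\chi\nu)$. The \emph{exponents} of a representation are the ordered triples of characters in the corresponding Jacquet module.

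\begin{itemize}
\item[(S1)] $\chi\oplus\chi\nu\oplus\chi'$, with $\chi'\notin\{\chi\nu^{-1},\chi,\chi\nu,\chi\nu^2\}$. The representation $P=\chi\times\chi\nu\times\chi'$ has length two and socle $\sigma=\St(\chi,\chi\nu)\times\chi'$. It is the standard module for $N=0$. The elementary pair is $\sigma\subset P$.

\item[(S2)] $\chi\oplus\chi\nu\oplus\chi\nu^2$. The representation $P=\chi\times\chi\nu\times\chi\nu^2$ has four constituents $\sigma_J$, for $J\subset\{1,2\}$. We have $i\in J$ if and only if $N$ is non-zero on $\chi\nu^{i-1}$ in $r(\sigma_J)$. Equivalently, $\chi\nu^{i-1}$ precedes $\chi\nu^i$ in the exponents of $\sigma_J$. The standard module $I_J$ is the smallest subrepresentation of $P$ having $\sigma_J$ as a constituent:
\[
I_{12}=\sigma_{12},\quad I_1=\St(\chi,\chi\nu)\times\chi\nu^2,\quad I_2=\chi\times\St(\chi\nu,\chi\nu^2),\quad I_\emptyset=P.
\]
The elementary pairs are $I_{12}\subset I_2$ and $I_1\subset I_\emptyset$.

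\item[(S3)] $\chi\oplus\chi\oplus\chi\nu^{\pm1}$. There are two irreducible representations. The one with $N=0$ is a twist of a spherical representation.
\end{itemize}

For each elementary pair $\sigma\subset\tilde\sigma$, the character $\chi$ precedes $\chi\nu$ in all exponents of $\sigma$, and follows it in all exponents of $\sigma':=\tilde\sigma/\sigma$. Moreover $\tilde\sigma$ has the form $\chi\times\tau$.

\subsubsection{Non-split places}

See \cite[\S12.2, \S13.1]{Ro}. The semisimple parameter is $\chi\oplus\chi_0\oplus\chi^{-c}$, where $\chi^{-c}=(\chi^c)^{-1}$ and $\chi_0$ is conjugate-orthogonal. There are two cases.

\begin{itemize}
\item[(U1)] $\chi\nu=\chi_0$. The irreducible representations are a twisted Steinberg representation $\sigma$, with $N$ regular, and a character $\sigma'$, with $N=0$.
\item[(U2)] $\chi\nu^{1/2}$ is conjugate-symplectic, so that $\chi\nu=\chi^{-c}$. The irreducible representations are $\sigma=\pi^2$ and $\pi^s$, which form the $L$-packet with $N\neq0$, and $\sigma'=\pi^n$, with $N=0$.
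\end{itemize}

In both cases the standard module $P$ for $N=0$ is a principal series with socle $\sigma$ and quotient $\sigma'$. The elementary pair is $\sigma\subset P$. The Weyl conjugate principal series $P'$ has socle $\sigma'$ and quotient $\sigma$.

The group $G_v$ has compact centre and rank one, so $\Ext^i$ vanishes for $i\geq2$. By Frobenius reciprocity, $\RHom(\sigma,P)$ and $\RHom(\sigma',P')$ equal $\Ql\oplus\Ql[-1]$, while
\begin{equation}\label{van}
\RHom(\sigma',P)=\RHom(\sigma,P')=0 .
\end{equation}
It follows that
\begin{equation}\label{ext}
\begin{gathered}
\RHom(\sigma,\sigma)=\RHom(\sigma',\sigma')=\Ql,\\
\RHom(\sigma,\sigma')=\RHom(\sigma',\sigma)=\Ql[-1].
\end{gathered}
\end{equation}

\subsection{Cohomology of Picard surfaces}\label{picard}

We use the following results of \cite{Ro,BR}, after replacing the Shimura datum by its conjugate if necessary. The interior cohomology decomposes as
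\[
H^2_!(X_K,\Ql)(1)=\bigoplus\pi_f^K\otimes V(\pi_f),
\]
and $V(\pi_f)^{\sss}$ is contained in $\rho_\pi$.

If $\rho_\pi$ is irreducible, then $V(\pi_f)=\rho_\pi$, and $\pi_f$ occurs exactly once in the locally constant functions on $G(F)\backslash G(\A_{F,f})$.

Suppose instead that $\pi$ is in a cohomological packet transferred from a cuspidal packet of $\U(2)\times\U(1)$, with $\rho_\pi=\rho_2\oplus\eta$ and $\rho_2$ irreducible. Then $V(\pi_f)$ is $\rho_2$ or $\eta$. Replacing one local component by the other member of a packet $\{\pi^2,\pi^s\}$ exchanges the two possibilities.

A finite disjoint union of copies of $X_{K,\bar E}$ is a moduli space of abelian varieties, compatibly with the Hecke action \cite{RSZ}. This gives the smooth models that we use at auxiliary places of good reduction.

\subsection{Interpolation}\label{interp}

Let $Y_K=G(F)\backslash G(\A_{F,f})/K$, and let $\partial_K$ be the Borel--Serre boundary of $X_K$. For $K=K_SK^S$ and $\Lambda=\OO/l^m$, consider the finite groups
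\[
H^0(Y_K,\Lambda),\quad H^i(X_K,\Lambda),\quad H^i_c(X_K,\Lambda),\quad H^i(\partial_K,\Lambda).
\]
Let $\T$ be the closure of the image of $\HH$ in the product of all their endomorphism rings. It is a compact commutative ring. It acts on $\Pi_x$ and on $H_x$ through a continuous extension of $x$.

For $u$ a place of $E$ not above $S$, let $t_u$ be the spherical Hecke operator that acts on each unramified $\tau$ by $\tr r(\tau)(\Frob_u)$. By the Chebotarev theorem and compactness, for each $g\in\Gamma$ we can choose $a(g)\in\T$ such that $(g,a(g))$ is a limit of pairs $(\Frob_u,t_u)$ with $u$ split. Then $x(a(g))=\tr\rho_x(g)$, and $a(g)$ acts on a classical $\pi$ by $\tr\rho_\pi(g)$.

\begin{lem}\label{ss}
For $g\in W_w$, let $z_g$ be the element of the Bernstein centre of $G_v$ that acts on each irreducible $\tau$ by $\tr r(\tau)(g)$. Then $z_g$ acts on $\Pi_x$ by $\tr\rho_x(g)$. In particular $r(\tau)^{\sss}\simeq r^{\sss}$ for every irreducible subquotient $\tau$ of $\Pi_x$.
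\end{lem}

\begin{proof}
The element $z_g$ exists because $r(\tau)^{\sss}$ is compatible with parabolic induction. On the locally constant functions of level $K'$ we have $z_g=a(g)$. This follows from Theorem~\ref{classical}, and from its analogues in lower dimension for forms with non-cuspidal base change. These functions are dense in $\Pi^{K'}$, and both operators are continuous.
\end{proof}

The same argument applies at the places outside $S$. So their spherical Hecke algebras act on $\Pi_x$ by the scalars given by $\rho_x$, and discarding finitely many places from $\HH$ leaves $\Pi_x$ unchanged.

\section{Auxiliary places and proof of Proposition~\ref{global}}

From now on $\rho_x$ is irreducible.

\subsection{Existence of the places}

\begin{lem}\label{places}
\begin{enumerate}
\item There are infinitely many places $v_1$ of $F$, of degree one and inert in $E$, such that $\tr\rho_x(\Frob_{w_1})\neq3$ for $w_1\mid v_1$.
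\item There are infinitely many places $w_2$ of $E$, above primes $p_2$ totally split in $E$, such that no two eigenvalues of $\rho_x(\Frob_{w_2})$ have ratio $p_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Chebotarev it suffices to show that $g\mapsto\tr\rho_x((g\gamma)^2)$ is not identically $3$ on $\Gamma$. Otherwise \eqref{pol} gives $\tr(hB\,{}^th^{-1}B^{-1})=3$ for all $h$ in the Zariski closure of $\rho_x(\Gamma)$. Average over a maximal compact subgroup of its complex points, which still acts irreducibly. By Schur orthogonality the average of $hB\,{}^th^{-1}$ is ${}^tB/3$. So the average of the trace is $1$, a contradiction.

(2) Let $\varepsilon$ be the cyclotomic character, and let $\mathcal G$ be the Zariski closure of the image of $(\rho_x,\varepsilon)$ in $\mathrm{PGL}_3\times\mathbb G_m$. It is reductive and surjects onto $\mathbb G_m$, so it has a central cocharacter whose second component is non-trivial. The first component is trivial by Schur's lemma. Hence $\mathcal G\supset1\times\mathbb G_m$.

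The function $\prod_{i\neq j}(1-\varepsilon^{-1}\alpha_i/\alpha_j)$, where the $\alpha_i$ are the eigenvalues, is therefore not identically zero on the identity component of $\mathcal G$. So it does not vanish identically on any open subgroup of $\Gamma$, and we conclude by Chebotarev.
\end{proof}

Fix such places, with distinct odd residue characteristics $p_1$ and $p_2$, unramified in $E$ and prime to $S$. Discard from $\HH$ the places above $p_1$ and above the residue characteristic of $v$.

\subsection{Cohomology in low degree}

Let $\Delta\in\HH$ be the operator at $w_2$ with Satake transform $\prod_{i\neq j}(1-p_2\alpha_i/\alpha_j)$. Then $x(\Delta)\ne0$. We prove (a) by a Lefschetz argument, in the spirit of \cite{Bo1}. Write $p=p_2$ and $\Lambda=\OO/l^m$.

The surface $X_K$ has good reduction at $w_2$, with a smooth toroidal compactification if $F=\Q$. So we may work on the geometric special fibre $X$. It carries a $p$-divisible group $\mathcal A$ of dimension $1$ and height $3$. The non-ordinary locus $D$ is a smooth projective curve. Its complement in the minimal compactification $j:X\to X^*$ is affine, being the non-vanishing locus of the Hasse invariant.

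By Artin vanishing and duality, $H^i_c(X^*\setminus D,Rj_*\Lambda)=0$ for $i\leq1$. So for $i\le 1$ the restriction maps
\[
H^i(X,\Lambda)\longrightarrow H^i(D,\Lambda)\longrightarrow H^i(D^0,\Lambda)
\]
are injective, where $D^0\subset D$ is the dense open subset on which the connected part of $\mathcal A$ has height $2$.

The Hecke operator $T_k$ comes from the finite flat correspondence that classifies subgroups of $\mathcal A[p]$ of order $p^k$. This correspondence preserves $D^0$, and trace maps commute with base change. On the perfection of $D^0$, division by the connected subgroup of order $p$ and by the \'etale one define commuting operators $y$ and $y'$ on cohomology. The multiplicities are found by counting subspaces of $\mathbb F_p^3$ according to their intersection with a fixed plane. We get
\[
T_1=(p+1)y+p^2y',\qquad T_2=y^2+(p^2+p)yy',\qquad T_3=y^2y'.
\]
On $H^i(D^0,\Lambda)$ the Hecke polynomial therefore factors:
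\[
Z^3-T_1Z^2+pT_2Z-p^3T_3=(Z-y)(Z-py)(Z-p^2y').
\]
Two of the roots have ratio $p$, so $\Delta$ acts by zero. This proves (a).

\subsection{Passing identities to the limit}

\begin{lem}\label{transfer}
Let $Q$ be a family of $\T$-linear endomorphisms of the groups $H^2(X_K,\OO/l^m)$, compatible with the transition maps in $K$ and $m$. If $Q$ kills $H^2_!(X_K,\Ql)$ for every $K$, then $Q$ kills $H_x$.
\end{lem}

\begin{proof}
We first find $\beta\in\T$ with $x(\beta)\ne0$ that kills the boundary cohomology. If $F\neq\Q$, take $\beta=1$. Let $F=\Q$. As $\rho_x$ is irreducible, some $g_0$ in the commutator subgroup of $\Gamma$ has $\tr\rho_x(g_0)\neq3$. Put $\beta=a(g_0)-3$.

Let $T\mathcal N$ be a Borel subgroup of $G'$. The components of $\partial_K$ are nilmanifolds, whose higher cohomology with coefficients in $\Lambda=\OO/l^m$ dies as $K_l$ shrinks. Hence
\[
H^i(\partial_K,\Lambda)=H^i\bigl(K_S,\ \mathcal C^\infty(T(\Q)\mathcal N(\A_f)\backslash G'(\A_f)/K^S,\Lambda)\bigr).
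\]
For $u$ split, of norm $q$, the operator $t_u$ acts on this finite group as $qs_1+s_2+q^{-1}s_3$. Here the $s_i$ are the translations by the images in $T(\Q)\backslash T(\A_f)$ of a uniformizer under the three coordinate cocharacters. When $\Frob_u$ tends to $g_0$, class field theory shows that the $s_i$ tend to $1$, and that $q$ tends to $1$ in $\mathbb Z_l$. So $\beta$ acts by zero.

Now $\Delta$ is its own transpose, so it kills $H^3_c(X_K,\Lambda)$ by (a) and duality. Hence $\Delta\beta$ kills $H^3(X_K,\OO)$, and so maps $H^2(X_K,\Lambda)$ into the image of $H^2(X_K,\OO)$. Next, $Q\beta$ maps $H^2(X_K,\OO)$ into its torsion subgroup, which $\Delta$ kills by (a). Thus $(\Delta\beta)^2Q$ vanishes at every finite level, hence on $H$. Finally $x(\Delta\beta)\neq0$.
\end{proof}

\subsection{End of the proof of Proposition~\ref{global}}

For $g_1,g_2,g_3\in\Gamma$, form the polarized Cayley--Hamilton expression of degree $3$, with each trace $\tr(g)$ replaced by $a(g)$. It kills $H^2_!(1)$. Indeed, the characteristic polynomial of any element of $\Ql[\Gamma]$ on $V(\pi_f)$ divides its characteristic polynomial on $\rho_\pi$.

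By Lemma~\ref{transfer}, $\Ql[\Gamma]$ acts on $H_x$ through the Cayley--Hamilton quotient for the pseudocharacter $\tr\rho_x$. As $\rho_x$ is irreducible, this quotient is $\End(\rho_x)$ \cite[\S1.4]{BC}. This proves (b).

For (c), reduce $X_K$ at $w_1$, and write $p=p_1$. The components of the supersingular locus are smooth projective curves. They are indexed by $Y_K$, compatibly with the Hecke action away from $p$ (\cite{XZ}, \cite[\S4]{LTXZZ}). Cycle classes and restriction give maps
\[
H^0(Y_K,\Lambda)\xrightarrow{\ \cl\ }H^2(X_K,\Lambda)(1)\xrightarrow{\ \res\ }H^0(Y_K,\Lambda).
\]
Each curve has self-intersection $(1-2p)(p+1)$. It meets its $p(p^3+1)$ neighbours under the standard Hecke operator $T_{v_1}$ once each, and no other component \cite[\S1.3]{XZ}. The Satake transform of $T_{v_1}$ is $p^2(\alpha+\alpha^{-1})+p-1$, so
\[
\res\circ\cl=T_{v_1}+(1-2p)(p+1)=p^2(t_{w_1}-3).
\]
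On $\Pi_x$ this is a non-zero scalar, by the choice of $v_1$. Thus $\Pi_x$ is a direct summand of $H_x$.

For the converse, put $e=\cl\circ\res$. Choose $g_1,\dots,g_9\in\Gamma$ whose images form a basis of $\End(\rho_x)$. Let $d$ be the determinant of the matrix $(a(g_ig_j))$, and let $(d_{ij})$ be its adjugate. Then $x(d)\neq0$. We claim that
\[
Q=d\Bigl(\sum_{i,j}d_{ij}\,g_i\,e\,g_j-d\,p^2\bigl(a(\Frob_{w_1})-3\bigr)\Bigr)
\]
kills each summand $\pi_f^K\otimes V(\pi_f)$.

This is clear if $d$ vanishes on $\pi$. Otherwise $\rho_\pi$ is irreducible, and the $\rho_\pi(g_i)$ form a basis of $\End(\rho_\pi)$. By the multiplicity statements of \S\ref{picard}, $e$ acts through an element $Y\in\End(\rho_\pi)$ whose trace is the eigenvalue of $\res\circ\cl$ on $\pi_f^K$. Now $\sum h_iYh_i^\vee=\tr Y$ whenever $(h_i)$ and $(h_i^\vee)$ are dual bases of a matrix algebra for the trace form. The claim follows.

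By Lemma~\ref{transfer}, the operator $\sum d_{ij}\,g_i\circ\cl\circ\res\circ g_j$ is a non-zero scalar on $H_x$. It factors $G_v$-equivariantly through $\Pi_x^{\oplus9}$, which proves (c). \qed

\section{Proof of Proposition~\ref{mazur}}

\subsection{Sheaves on the stack of bundles}

\subsubsection{}\label{igusa}

Let $\DD$ be the category $D_{\rm lis}(\mathrm{Bun}_G,\Ql)$ of \cite{FS} for the group $G_{F_v}$. Write $i_b$ for the inclusion of a stratum, and $i_1$ for that of the trivial bundle. The Shimura datum gives a minuscule cocharacter $\mu$, defined over $E_w$, and a Hecke operator $T_\mu$. For $\FF\in\DD$ put
\[
C(\FF)=i_1^*T_\mu\FF .
\]
This is a complex of smooth representations of $G_v$ with an action of $W_w$. It is the cohomology of the flag variety $\mathbb P^2$ with coefficients in the pullback of $\FF(1)[2]$.

Daniels, van Hoften, Kim and Zhang \cite[Theorem I and \S5]{DHKZ} construct Igusa stacks for all Shimura data of abelian type, at all primes. They prove that the direct image $\FF$ of the constant sheaf $\Lambda=\OO/l^m$ from the Igusa stack satisfies
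\[
C(\FF)\simeq\varinjlim_{K_v}R\Gamma(X_{K_vK^v},\Lambda)(1)[2],
\]
equivariantly for $G_v\times W_w$ and for the Hecke operators away from $v$. Their statement is over $\Q_p$. To obtain this form, restrict to the trivial bundle at the other places above $p$, take invariants there, and use \cite[\S IX.6]{FS}.

For $K_v$ pro-$p$, the functor $C(-)^{K_v}$ is corepresented by a compact object, so it commutes with limits and colimits. Taking limits over $m$ and the level, and then extending scalars, we obtain objects of $\DD$ with Hecke action of two kinds. The \emph{classical} ones compute the cohomology with coefficients in $\Ql$ at level $K^v$. The \emph{completed} one computes completed cohomology \cite{Em0}. For the latter, $H^0(C(\FF))=H$, and $C(\FF)$ has no cohomology in degrees below $-2$.

\subsubsection{}\label{spectral}

Let $\varphi$ be a semisimple parameter of type (S1), (S2), (U1) or (U2). It is a sum of three distinct characters. By \cite[Theorem I.9.6]{FS}, it is the Fargues--Scholze parameter of the constituents of $P$. Let $\DD_\varphi\subset\DD$ consist of the compact objects with admissible stalks that are killed by a power of the maximal ideal of $\varphi$ in the spectral Bernstein centre. Their stalks are bounded complexes of finite length, and Hecke operators preserve $\DD_\varphi$ \cite[\S IX.2, \S IX.5]{FS}.

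For $\tau$ with $i_{1!}\tau\in\DD_\varphi$, put $A(\tau)=T_{\mu^{-1}}i_{1!}\tau$. By adjunction,
\[
\RHom(A(\tau),\FF)=\RHom_{G_v}(\tau,C(\FF)).
\]

By the spectral action \cite[Theorem X.1.1]{FS}, $T_{\mu^{-1}}$ is the action of a vector bundle of rank $3$ on the stack of parameters, with its tautological action of $W_w$. The three characters of $\varphi$ are distinct. So, over an \'etale neighbourhood of $\varphi$ in the coarse moduli space, this bundle is a sum of three line bundles.

The restriction of $T_{\mu^{-1}}$ to $\DD_\varphi$ is therefore a sum of three \emph{autoequivalences} $\mathcal T_\psi$, one for each character $\psi$ of $\varphi$. Their inverses are the summands of $T_\mu$. Put $A_\psi(\tau)=\mathcal T_\psi i_{1!}\tau$. The functor $A_\psi$ is fully faithful. With the normalization of \S\ref{picard},
\[
\RHom(A_\psi(\tau),\FF)=\RHom(\tau,C(\FF))_\psi ,
\]
where the subscript denotes the generalized $\psi$-eigenspace of the Weil--Deligne action.

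The group $W_w$ acts continuously on $A(\tau)$ through the finite-dimensional algebra $\End A(\tau)$. Its monodromy operator gives morphisms
\[
N:A_{\psi\nu}(\tau)\longrightarrow A_\psi(\tau),
\]
which induce the usual $N$ on $\RHom(\tau,C(\FF))$.

\subsubsection{}\label{strata}

For $\theta$ an irreducible representation of $G_b(F_v)$, put $C_b(\theta)=C(i_{b*}\theta)$. Then
\begin{equation}\label{stalk}
\RHom(i_b^*A_\psi(\tau),\theta)=\RHom(\tau,C_b(\theta))_\psi .
\end{equation}
Since the stalks have finite length, these groups detect whether a stalk vanishes, and whether a map of stalks is an isomorphism.

The complex $C_b(\theta)$ is the cohomology of a Newton stratum of $\mathbb P^2$. The non-basic strata are Hodge--Newton decomposable, so their cohomology is parabolically induced \cite{GI}. Up to shift, the complexes are as follows. The closed stratum is called \emph{ordinary}.

\emph{Non-split $v$.} There are two strata. The basic one is open, with $G_b\simeq G_{F_v}$. The ordinary one is the set of rational Borel subgroups. For the latter, $C_b(\theta)$ is a principal series, and $W_w$ acts on it by a character $\psi$ obtained from $\theta\circ\mu$ by class field theory. This principal series has parameter $\psi\oplus\psi_0\oplus\psi^{-c}$ for some $\psi_0$.

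The constant sheaf fixes the orientation: it gives $\psi=\nu$ and the principal series that contains the trivial representation. So in cases (U1) and (U2), $\psi=\chi$ goes with $P$, and $\psi=\chi^{-c}$ goes with $P'$. The character $\chi_0$ does not occur.

\emph{Split $v$.} There are three strata $b_h$, for $h=1,2,3$, induced from the Drinfeld spaces $\Omega^{h-1}$. The group $G_{b_h}(F_v)$ is $D_h^\times\times\GL_{3-h}(F_v)$, with $D_h$ a division algebra of degree $h$. If $\theta$ is not a character on $D_h^\times$, the cohomology is supercuspidal on $\GL_h$ and does not contribute to \eqref{stalk} \cite{Da2}. Otherwise, by \cite{SS,Da1}, there are a character $\psi$ and a representation $\theta'$ such that
\begin{align*}
C_{b_1}(\theta)&=(\psi\times\theta')\otimes\psi,\\
C_{b_2}(\theta)&=(\St(\psi,\psi\nu)\times\theta')\otimes\psi\ \oplus\ (1(\psi,\psi\nu)\times\theta')[1]\otimes\psi\nu,\\
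C_{b_3}(\theta)&=\sigma_{12}\otimes\psi\ \oplus\ \sigma_2[1]\otimes\psi\nu\ \oplus\ \sigma_\emptyset[2]\otimes\psi\nu^2 .
\end{align*}
In the last line the $\sigma_J$ are the constituents of $\psi\times\psi\nu\times\psi\nu^2$. The orientation can again be read from the constant sheaf. In particular the middle term is $\sigma_2$, because the Gysin sequence embeds $H^1(\Omega^2)$ in $1(\nu^{-1},1)\times\nu$.

Dat's theorem \cite{Da1} states that $N$ has nilpotency order exactly $h$ on the cohomology complex of $\Omega^{h-1}$. So $N$ maps each summand to the next by a non-zero class in a one-dimensional group $\Ext^1_{\GL_h}$.

\subsection{The monodromy triangle}

\begin{lem}\label{triangle}
For every elementary pair $\sigma\subset\tilde\sigma$ there is an exact triangle
\[
A_{\chi\nu}(\sigma)\xrightarrow{\ N\ }A_\chi(\sigma)\longrightarrow A_\chi(\tilde\sigma)\longrightarrow ,
\]
whose second map is induced by the inclusion. In case {\rm(U2)} we also have $A_{\chi\nu}(\sigma)\simeq A_{\chi_0}(\pi^s)$.
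\end{lem}

\subsubsection{Proof at a split place}

We check three assertions by means of \eqref{stalk}.

\emph{The ordinary stalks of $A_{\chi\nu}(\sigma)$ and $A_\chi(\sigma')$ vanish.} By Frobenius reciprocity, $\RHom(\tau,\psi\times\theta')=0$ unless $\tau$ has an exponent beginning with $\psi$. No exponent of $\sigma$ begins with $\chi\nu$, and no exponent of $\sigma'$ begins with $\chi$.

\emph{The other stalks of $A_\chi(\tilde\sigma)$ vanish.} Let $h\geq2$. As $\chi\nu^{-1}$ is not a character of $\varphi$, only the first summand of $C_{b_h}(\theta)$, with $\psi=\chi$, can contribute. In all its exponents $\chi$ precedes $\chi\nu$, so none of them ends with $\chi$. Since $\tilde\sigma$ has the form $\chi\times\tau$, second adjointness gives the vanishing.

\emph{The map $N$ is an isomorphism on the stalks with $h\geq2$.} In case (S2), the summand $\St(\chi\nu,\chi\nu^2)\times\theta'$ carries the character $\chi\nu$. It contributes nothing, because no exponent of $\sigma$ ends with $\chi$. So we may assume $\psi=\chi$.

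By Dat's theorem, the fibre of $N$ from the first summand of $C_{b_h}(\theta)$ to the second is given by the unique non-split extension. It is $\chi\nu\times\chi\times\theta'$ for $h=2$, and $\St(\chi\nu,\chi\nu^2)\times\chi$ for $h=3$. The functor $\RHom(\sigma,-)$ kills both, since no exponent of $\sigma$ begins with $\chi\nu$ or ends with $\chi$.

Work on the open substack formed by the three strata. Let $i$ be the closed ordinary stratum and $j$ its complement. The three assertions identify $A_{\chi\nu}(\sigma)$ with $j_!j^*A_\chi(\sigma)$, and $A_\chi(\tilde\sigma)$ with $i_*i^*A_\chi(\sigma)$. The triangle of the lemma is then the excision triangle. \qed

\subsubsection{Proof at a non-split place}

Put
\[
R_1=A_{\chi\nu}(\sigma),\qquad R_2=A_\chi(\sigma')[-1].
\]
The sequence $0\to\sigma\to P\to\sigma'\to0$ gives a triangle $R_2\to A_\chi(\sigma)\to A_\chi(P)$. By full faithfulness and \eqref{ext}, its first map spans $\Hom(R_2,A_\chi(\sigma))$. So it suffices to prove that $R_1\simeq R_2$ and that $N:R_1\to A_\chi(\sigma)$ is non-zero.

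By \eqref{van} and \S\ref{strata}, the ordinary stalks of $R_1$ and $R_2$ vanish. So both are supported on the non-trivial basic stratum.

Since $\chi_0$ never occurs on the ordinary stratum, $\mathcal T_{\chi_0}$ takes objects supported on the trivial stratum to objects supported on the other basic stratum. Apply the same argument to the pure inner form $G_b$, whose stack of bundles is the same, and to the inverse cocharacter. It shows that $\mathcal T_{\chi_0}^{-1}$ goes the other way. Hence $R_k=A_{\chi_0}(R_k')$ for a bounded complex $R'_k$ of representations of $G_v$ of finite length.

For every $\FF$, writing $C=C(\FF)$, we therefore have functorial isomorphisms
\begin{equation}\label{compare}
\begin{gathered}
\RHom(R_1',C)_{\chi_0}\simeq\RHom(\sigma,C)_{\chi\nu},\\
\RHom(R_2',C)_{\chi_0}\simeq\RHom(\sigma'[-1],C)_{\chi}.
\end{gathered}
\end{equation}
Full faithfulness and \eqref{ext} give $\RHom(R'_k,R'_k)=\Ql$. Since $\Ext^2$ vanishes for $G_v$, every bounded complex is the sum of its shifted cohomology groups. So $R_k'=\tau_k[n_k]$ for a representation $\tau_k$ with $\End\tau_k=\Ql$.

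We identify $R'_k$ by applying \eqref{compare} to classical objects. The lemma is local, so we may replace $F$ by a totally real quadratic extension in which $v$ splits. The surfaces are then projective. We take the part of $C$ that belongs to a given representation $\pi_f^v$ of the group away from $v$. Cohomological cuspidal representations with prescribed square-integrable components at finitely many non-split places exist by \cite{Cl}.

\emph{Case {\rm(U2)}.} The packet $\{\pi^2,\pi^s\}$ is the transfer of a twisted Steinberg representation of $\U(2)\times\U(1)$. Globalize this representation, requiring it to be a twisted Steinberg representation at a second non-split place as well. By \S\ref{picard}, a suitable choice of the component at the second place gives a part of $C$ equal to
\[
\sigma\otimes\rho_2\ \oplus\ \pi^s\otimes\eta .
\]
At $w$, the character $\eta$ restricts to $\chi_0$, and $\rho_2$ has characters $\chi$ and $\chi\nu$ with $N\neq0$ \cite{Ca}. So $N:R_1\to A_\chi(\sigma)$ is non-zero.

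By \eqref{compare} and \eqref{ext}, $\RHom(R'_k,\pi^s)=\Ql$ for $k=1,2$. The representation $\pi^s$ is projective and injective, and $\tau_k$ is indecomposable. Hence $R_1'\simeq R_2'\simeq\pi^s$. This proves both assertions of the lemma in this case.

\emph{Case {\rm(U1)}.} Here $\chi\nu=\chi_0$, so $R_1'=\sigma$. A cuspidal $\pi$ with $\pi_v=\sigma$ gives a part $\sigma\otimes\rho_\pi$ of $C$, on which $N$ is regular. So $N\neq0$, and $\RHom(R_2',\sigma)=\Ql$.

The character $\sigma'$ extends to an automorphic character trivial at infinity. The corresponding part of $C$ is
\[
\sigma'\otimes\bigl(\chi\nu^2[2]\oplus\chi\nu\oplus\chi[-2]\bigr),
\]
and it gives $\RHom(R_2',\sigma')=\Ql[-1]$.

The first equality forces $n_2\in\{0,-1\}$, and the second forces $n_2\in\{0,1\}$. So $n_2=0$. Then $\sigma$ is a quotient of $\tau_2$, and $\Ext^1(\tau_2,\sigma)=0$. As $\Ext^2$ vanishes, $\Ext^1(-,\sigma)$ vanishes on every subrepresentation of $\tau_2$. So $\sigma'$ is not a subrepresentation of $\tau_2$, and therefore $\sigma$ is one. The composite $\tau_2\to\sigma\to\tau_2$ is a non-zero endomorphism, hence a scalar. Thus $R_2'\simeq\sigma=R_1'$. \qed

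\subsection{End of the proof of Proposition~\ref{mazur}}

Take the completed object $\FF$ of \S\ref{igusa}, and put $C=C(\FF)$. Lemma~\ref{triangle} gives an exact sequence of $\HH$-modules
\[
\Hom(\sigma,C[-1])_{\chi\nu}\to\Hom(\tilde\sigma,C)_\chi\to\Hom(\sigma,C)_\chi\xrightarrow{N}\Hom(\sigma,C)_{\chi\nu}.
\]
By Proposition~\ref{global}(a), $\Delta$ kills the two cohomology groups of $C$ in negative degree. So $\Delta^2$ kills the first term. For each $\tau$, it also kills the kernel and cokernel of $\Hom(\tau,C)\to\Hom(\tau,H)$.

Since $x(\Delta)\neq0$, an $\HH$-linear map whose kernel and cokernel are killed by a power of $\Delta$ is bijective on $x$-eigenspaces. Using $H_x=\rho_x\otimes M$, we obtain an exact sequence
\[
0\to r_\chi\otimes\Hom(\tilde\sigma,M)\to r_\chi\otimes\Hom(\sigma,M)\xrightarrow{N\otimes1}r_{\chi\nu}\otimes\Hom(\sigma,M),
\]
in which $r_\chi$ and $r_{\chi\nu}$ are lines. The last map is zero if $Nr_\chi=0$, and injective otherwise. This gives the first two assertions. In case (U2), the isomorphism $A_{\chi\nu}(\sigma)\simeq A_{\chi_0}(\pi^s)$ gives the third in the same way. \qed

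\section{Proof of the main theorem}

\subsection{The cases given by interpolation}

If $r^{\sss}$ is not in the list of \S\ref{local}, then $r$ is the only parameter with this semisimplification, and Lemma~\ref{ss} proves the theorem.

Suppose that $r$ is of type (S3). As it is not exceptional, $N\neq0$. If the representation with $N=0$ were a subquotient of $\Pi_x$, then $\Pi_x$ would contain a vector on which $\GL_3(\OO_{E_w})$ acts by $\chi\circ\det$.

On classical forms of this type, inertia at $w$ acts by the scalar $\chi$. So these forms are killed by $a(gh)-\chi(h)a(g)$, for $g\in\Gamma$ and $h$ in the inertia group. By density, $\tr\rho_x(gh)=\chi(h)\tr\rho_x(g)$. Irreducibility gives $\rho_x(h)=\chi(h)$, contradicting $N\neq0$.

\subsection{The remaining cases}

Let $r$ be of type (S1), (S2), (U1) or (U2). By Proposition~\ref{global}(c), Lemma~\ref{ss} also holds for $M$. In case (U2), write $M=M'\oplus(\pi^s\otimes U')$, where $M'$ has no supercuspidal subquotient. In the other cases put $M'=M$. All irreducible subquotients of $M'$ are then constituents of $P$. Let $\sigma_{\rm gen}$ be the socle of $P$, and let $\theta$ be the character from which $P$ is induced.

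In case (S2) we also apply Proposition~\ref{mazur} at the place $w^c$. The two identifications of $G_v$ with $\GL_3$ differ by inverse transpose, and $r$ is replaced by its dual. So the proposition also holds for the pair $I_{12}\subset I_1$, with the $\chi\nu$-line in place of the $\chi$-line.

\begin{lem}\label{embed}
There is a vector space $U$ with $\sigma_{\rm gen}\otimes U\subset M'\subset P\otimes U$.
\end{lem}

\begin{proof}
The diagonal torus acts on the Jacquet module of $M'$. By class field theory this action gives three commuting operator-valued characters of $W_w$. Their sum at $g$ is the action of $z_g$, that is, the scalar $\tr r(g)$.

Their values at $g$ therefore satisfy the characteristic polynomial of $r(g)$, and the torus acts through a finite-dimensional algebra. On each local factor of this algebra, the three characters lift the three distinct characters of $r^{\sss}$ and have constant sum. By linear independence, applied modulo successive powers of the maximal ideal, they are constant. So the Jacquet module is a direct sum of characters, and $M'$ is a union of subrepresentations of finite length.

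Proposition~\ref{mazur} gives $\Hom(\tilde\sigma/\sigma,M)=0$ for each of our pairs. Every constituent of $P$ other than $\sigma_{\rm gen}$ is a quotient of one of these $\tilde\sigma/\sigma$. So $\sigma_{\rm gen}$ is the only irreducible subrepresentation of $M'$, up to isomorphism.

Let $U$ be the $\theta$-eigenspace of the Jacquet module. Frobenius reciprocity gives a map $M'\to P\otimes U$. It is injective on the socle, hence injective. The exponent $\theta$ occurs once in $P$, and it belongs to $\sigma_{\rm gen}$. So the cokernel has no constituent $\sigma_{\rm gen}$, and the image contains $\sigma_{\rm gen}\otimes U$.
\end{proof}

The representation $P$ is multiplicity-free. A subrepresentation $M'$ of $P\otimes U$ is therefore the sum of the subrepresentations $I\otimes U_I$, where $I$ runs over the subrepresentations of $P$ with irreducible cosocle and $U_I=\Hom(I,M')\subset U$.

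In cases (S1), (U1) and (U2), Proposition~\ref{mazur} gives $U_P=U$ if $N=0$, and $U_P=0$ otherwise. So $M'$ is $P\otimes U$ or $\sigma_{\rm gen}\otimes U$ respectively.

In case (S2), let $J$ be the subset with $r=r(\sigma_J)$. The proposition gives
\[
U_{I_2}=\begin{cases}U&1\notin J\\0&1\in J,\end{cases}\qquad
U_{I_1}=\begin{cases}U&2\notin J\\0&2\in J,\end{cases}\qquad
U_{I_\emptyset}=\begin{cases}U_{I_1}&1\notin J\\0&1\in J.\end{cases}
\]
Hence $M'=I_J\otimes U$.

In all cases, then, $M'=\sigma_{\rm gen}\otimes U$ if $r$ is generic, and $M'=I(r)\otimes U$ if it is not. We have $M\neq0$ because $\Pi_x\ne0$. In case (U2), Proposition~\ref{mazur} gives $U\simeq U'$, so both spaces are non-zero. Thus the conclusions of Theorem~\ref{main} hold for $M$.

Finally, by Proposition~\ref{global}, each of $\Pi_x$ and $M$ is a direct summand of a multiple of the other. In particular they have the same constituents. Since $\End I(r)=\Ql$, a direct summand of a multiple of $I(r)$ is again a multiple of $I(r)$. So the conclusions hold for $\Pi_x$. \qed

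\end{document}
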